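\documentclass[a4paper,10pt,DIV=10]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}
\allowdisplaybreaks

\begin{document}

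\title{The stability radius of the De Giorgi--Nash theorem for complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.}
In this work, we ask how large an imaginary part the De Giorgi--Nash theorem tolerates. In three dimensions, and for a real part with ellipticity ratio $K$, we show that the threshold is $\exp(-K^{1/3+o(1)})$. We first prove a maximum norm sensitivity estimate for real coefficients, which rests on a bound for the total variation of martingales with few values. Analytic continuation then gives H\"older continuity below the threshold. Finally, we construct unbounded solutions above it.
\end{abstract}

\section{Introduction}

Electric fields of low frequency in a heterogeneous conductor are governed by the complex admittivity, whose real part is the conductivity and whose imaginary part is the frequency times the permittivity. In composites, rocks and biological tissue these parameters are rough and vary over many orders of magnitude. The electric potential then solves an equation of the form
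\begin{equation}\label{eq:main}
\div\bigl((A+\ii S)\nabla u\bigr)=0
\end{equation}
with real, bounded and measurable matrix fields $A$ and $S$, where $A$ has a large ellipticity ratio $K$ and $S$ is small. It is natural to ask how small $S$ has to be to exclude infinite potentials.

For $S=0$ all solutions are H\"older continuous by the theorem of De Giorgi and Nash \cite{DG,Nash}. The Harnack inequality of Bombieri and Giusti \cite{BG} yields the H\"older exponent $\exp(-C\sqrt K)$, and Guerra \cite{Guerra} recently showed that this order is optimal in dimensions $d\ge3$. For general $S$ the theorem is false. Unbounded solutions are found in \cite{MNP} for $d\ge5$ and in \cite{Frehse} for $d\ge3$, and we refer to \cite{Mooney,AEK} for parabolic examples. Between these two situations lies the theorem of Auscher \cite{Auscher}, see also \cite{AT,HK}, which states that H\"older continuity and Gaussian heat kernel bounds persist if $\|S\|_\infty$ is sufficiently small. It is a standard tool for boundary value problems with complex coefficients \cite{HKMP}.

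The admissible size of $S$ is not specified in \cite{Auscher}. The argument needs a perturbation that is small compared with the H\"older exponent, so by \cite{Guerra} it does not reach beyond $\exp(-c\sqrt K)$. Explicit conditions are available in two other regimes. For coefficients close to a multiple of the identity, B\"ohnlein and Egert \cite{BE}, building on work of Koshelev, give a threshold that is optimal for systems. For arbitrary $K$, the theory of $p$-ellipticity \cite{CM,CD,DP} gives $u\in L^p_{\mathrm{loc}}$ with an explicit finite $p$ that tends to infinity as $\|S\|_\infty\to0$. To our knowledge, it has been open whether the threshold for boundedness is polynomial in $K$, like the constant in the real $L^\infty$ estimate, or as small as the H\"older exponent.

Our main contribution is to show that neither is the case, and to identify the correct exponent. In three dimensions the threshold $\theta_3(K)$ satisfies, for large $K$,
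\begin{equation}\label{eq:result}
\exp\bigl(-CK^{1/3}(\log K)^{2/3}\bigr)\le\theta_3(K)\le\exp\bigl(-cK^{1/3}\bigr).
\end{equation}
The exponent has the following explanation. A real coefficient can divide a neighborhood of a point into $N$ conical wells, each of which retains the value of a solution over roughly $\exp(\sqrt{K/N})$ dyadic scales. These wells act as the registers of a machine. With $N$ registers, a perturbation can be amplified by a factor exponential in $N$, but this takes exponentially many steps. The two constraints balance at $N\approx K^{1/3}$.

The finite counterpart of this mechanism is the coin problem for branching programs of bounded width. We borrow the restriction argument of Brody and Verbin \cite{BV} and Steinberger \cite{Steinberger}, and the amplification of Moore and Shannon \cite{MS} and Valiant \cite{Valiant}. Conical wells were introduced in \cite{Guerra}, where two static wells are used. Holomorphic families of coefficients are used for $L^p$ estimates in \cite{BE}.

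We proceed as follows. Section~\ref{sec:setting} introduces the stability radius and recalls the real theory. Section~\ref{sec:mart} bounds the total variation of martingales that are concentrated near few values. In Section~\ref{sec:real} we show that solutions of real equations give rise to such martingales, and deduce the sensitivity estimate. Section~\ref{sec:complex} passes to complex coefficients. The unbounded solutions are constructed in Section~\ref{sec:example}, which is independent of Sections~\ref{sec:mart}--\ref{sec:complex}.

\subsection{Notation}
The letters $c,C>0$ stand for constants that depend at most on the dimension, and $P$ stands for a quantity of the form $K^C$. All three may change from line to line. We always assume that $K$ exceeds a sufficiently large constant. The ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. Matrices carry the operator norm. Solutions are weak solutions of class $H^1$.

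\section{The complex conductivity equation}\label{sec:setting}

We denote by $\A_d(K)$ the set of measurable fields $A:\R^d\to\R^{d\times d}$ with
\[
A\xi\cdot\xi\ge|\xi|^2,\qquad |A\xi|^2\le K\,A\xi\cdot\xi\qquad\text{for all }\xi\in\R^d .
\]
The second condition is equivalent to $A^{-1}\xi\cdot\xi\ge K^{-1}|\xi|^2$. For symmetric $A$ the two conditions read $I\le A\le KI$. The class is invariant under transposition, rescaling and mollification, and its members satisfy $|A|\le K$.

\begin{definition}[Stability radius]
The number $\theta_d(K)$ is the supremum of all $\theta\ge0$ such that, for all $A\in\A_d(K)$ and all real matrix fields $S$ with $\|S\|_\infty\le\theta$, every solution $u\in H^1(B_1;\C)$ of \eqref{eq:main} is locally bounded.
\end{definition}

We use the real theory in the following quantitative form. It goes back to \cite{BG}, and is stated for the present class of coefficients in \cite[Theorems 2.4 and 2.5]{AK}.

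\begin{theorem}[\cite{BG,AK}]\label{thm:DGN}
Let $A\in\A_3(K)$ and let $u$ solve $\div(A\nabla u)=0$ in $B_1$. With $\alpha=\exp(-C\sqrt K)$ we have
\[
|u(x)|\le P\|u\|_{L^2(B_1)},\qquad |u(x)-u(y)|\le P|x-y|^\alpha\|u\|_{L^2(B_1)}\qquad\text{for }x,y\in B_{1/2}.
\]
If $u>0$, then $\sup_{B_{1/2}}u\le\exp(C\sqrt K)\inf_{B_{1/2}}u$.
\end{theorem}

Testing the equation for a positive solution $g$ with $\zeta^2g^\kappa$, where $\kappa\ne0$ and $\zeta$ is Lipschitz with compact support, gives the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\int\zeta^2g^{\kappa-1}|\nabla g|^2\le\frac{4K}{\kappa^2}\int g^{\kappa+1}|\nabla\zeta|^2 .
\end{equation}
For $\kappa=1$ no sign condition is needed.

Let $A\in\A_3(K)$ be smooth and let $\Omega\subset\R^3$ be a smooth bounded domain. The Green function with pole $y$ solves $-\div(A^T\nabla G)=\delta_y$ in $\Omega$ and vanishes outside $\Omega$. Testing with $\min(G,t)$ and using the Sobolev inequality gives $|\{G>t\}|\le Ct^{-3}$. Hence, with a constant independent of $K$, $\Omega$ and $y$,
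\begin{equation}\label{eq:green}
\int_{B_\rho(x)}G^2\le C\rho\qquad\text{for all }x\in\R^3,\ \rho>0 .
\end{equation}

\section{Martingales with few values}\label{sec:mart}

In this section $0<\eps\le1/4$ and $n\le1/\eps$. For a function $F$ of independent random variables $\phi_1,\dots,\phi_n$, we write $\E_kF$ for its average over $\phi_k$ alone, and $\E_BF$ for its average over all $\phi_k$ with $k\in B$. The first lemma adapts the argument of \cite{BV,Steinberger} to arbitrary transition probabilities.

\begin{lemma}\label{lem:influence}
Let $Z_0,\dots,Z_n$ be totally ordered sets with at most $N$ elements, and let $\phi_k:Z_{k-1}\to Z_k$ be independent random nondecreasing maps. Let $F=f(\phi_n\circ\dots\circ\phi_1(x_0))$ with $x_0\in Z_0$ and $|f|\le2$. Then
\[
\sum_{k=1}^n\E|F-\E_kF|\le\Lambda_N\bigl(\E|F|+\eps\bigr),\qquad\Lambda_N=\bigl(C\log(1/\eps)\bigr)^N .
\]
\end{lemma}

\begin{proof}
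We use induction on $N$. For $N=1$ the function $F$ is constant. For $N\ge2$ we extend the maps monotonically so that $Z_k=\{1,\dots,N\}$ for all $k$. A nondecreasing map of this set is either the identity or has at most $N-1$ values.

Put $q_k=\Prob(\phi_k\ne\id)$ and $\lambda=3\log(1/\eps)$. Split $\{1,\dots,n\}$ into consecutive blocks $B^1,\dots,B^m$ on which $\sum q_k\le\lambda+1$ and, except possibly on the last one, $\sum q_k\ge\lambda$. Let $n_B$ be the number of $k\in B$ with $\phi_k\ne\id$. Then $\Prob(n_B=0)\le\eps^3$ for all blocks but the last. For every block,
\[
\E(n_B-4\lambda)_+\le e^{-4\lambda}\,\E e^{n_B}\le e^{2(\lambda+1)-4\lambda}\le\eps^3 .
\]

We first compare single indices with blocks. Let $k\in B$, and let $F'$ arise from $F$ by replacing $\phi_k$ with an independent copy $\phi_k'$. Since $\E_BF$ does not depend on $\phi_k$, the triangle inequality and symmetry give
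\[
\E|F-\E_kF|\le\E|F-F'|\le2\,\E\bigl[|F-\E_BF|\one_{\phi_k\ne\phi_k'}\bigr]\le2\,\E\bigl[|F-\E_BF|(\one_{\phi_k\ne\id}+q_k)\bigr].
\]
Summing over $k\in B$ and using $|F-\E_BF|\le4$, we find
\begin{equation}\label{eq:block}
\sum_{k\in B}\E|F-\E_kF|\le12\lambda\,\E|F-\E_BF|+8\eps^3 .
\end{equation}

Next fix a parity, call the blocks $B^j$ of that parity with $j\le m-2$ free, and condition on all other blocks. Outside an event of probability $n\eps^3$, each free block is followed by a block whose composed map has at most $N-1$ values. Composing each free block with its successor then represents $F$ in the form of the lemma, with $N-1$ in place of $N$. We apply the induction hypothesis and remove the conditioning, which yields
\[
\sum_{B\text{ free}}\E|F-\E_BF|\le\Lambda_{N-1}(\E|F|+\eps)+4n^2\eps^3 .
\]
Each of the last two blocks satisfies $\E|F-\E_BF|\le2\E|F|$. Adding both parities and using \eqref{eq:block} proves the assertion with $\Lambda_N=C\lambda\Lambda_{N-1}$.
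\end{proof}

The \emph{potential} of a probability measure $\mu$ on $[-1,1]$ is the function $c\mapsto\int(s-c)_+\dd\mu(s)$. It is convex with slopes in $[-1,0]$, and outside $(-1,1)$ it depends only on the mean of $\mu$. The laws of a martingale have increasing potentials. In the next result the laws are only approximately supported on $N$ points, and the error of this approximation may be much larger than one step of the martingale.

\begin{theorem}\label{thm:variation}
Let $\mu_0,\dots,\mu_n$ be probability measures on $[-1,1]$ with equal means and potentials $V_0\le\dots\le V_n$, and put $\ell_i=\|V_i-V_{i-1}\|_\infty+\eps$. Let $E\ge1$. Assume that for each $i\ge1$ there is a set $Z_i\subset[-1,1]$ of at most $N$ points, containing $\pm1$, with
\[
\int\dist(s,Z_i)\dd\mu_i(s)\le E\ell_i .
\]
Then $\sum_{i=1}^n\ell_i\le E^2\bigl(C\log(1/\eps)\bigr)^{3N}$.
\end{theorem}

\begin{proof}
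The indices with $\|V_i-V_{i-1}\|_\infty\le\eps$ contribute at most $2$. For dyadic $h\in[\eps,1]$ let $J$ be the set of indices with $h/2<\|V_i-V_{i-1}\|_\infty\le h$. With $\Lambda=\Lambda_N\ge1$, it suffices to show
\begin{equation}\label{eq:class}
h\,|J|\le CN^3\Lambda^2E^2\log(1/\eps).
\end{equation}
Put $\eta=2Eh$ and $\Delta=14N\Lambda\eta$. Let $i_0=\min J$, and let $i_{k+1}$ be the first later index $i\in J$ with $\|V_i-V_{i_k}\|_\infty>\Delta$. This defines $i_0<\dots<i_m$. The piecewise affine interpolant $W_k$ of $V_{i_k}$ at the points of $Z_{i_k}$ is the potential of a probability measure $\nu_k$ on $Z_{i_k}$. The Green function of $-\partial_c^2$ on an interval is bounded by the distance to the endpoints, and therefore
\begin{equation}\label{eq:interp}
0\le W_k-V_{i_k}\le\eta .
\end{equation}

\emph{Step 1: a monotone Markov chain.} Call a Markov kernel monotone if it preserves the stochastic order. The potential $\widetilde W=\max(W_k,W_{k+1})$ arises from $W_k$ by taking the maximum with finitely many affine functions in turn. As in \cite{CW}, each of these operations replaces the potential by its chord on an interval. It thus sends the mass of that interval to the endpoints, by a monotone martingale kernel. We continue with the quantile coupling from the measure with potential $\widetilde W$ to $\nu_{k+1}$. Its kernel is monotone too, and its mean displacement is
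\[
\int|\widetilde W'-W_{k+1}'|\le2N\eta .
\]
Indeed, $\widetilde W-W_{k+1}=(W_k-W_{k+1})_+$ consists of at most $2N$ monotone pieces, and it takes values in $[0,\eta]$ by \eqref{eq:interp}.

The composed kernel is monotone, so its quantile functions at a uniform random variable define a random nondecreasing map $\phi_{k+1}$ between the supports of $\nu_k$ and $\nu_{k+1}$. Take these maps independent, and let one more independent map $\phi_0$ produce the initial state. We obtain a Markov chain $X_{k+1}=\phi_{k+1}(X_k)$ with laws $\nu_k$. The functions $e_k(x)=x-\E[X_{k+1}\mid X_k=x]$ satisfy $|e_k|\le2$ and $\E|e_k(X_k)|\le2N\eta$ for $k<m$.

\emph{Step 2: the number of large steps.} Put $e_m(x)=x$ and $M^l_k=\E[e_l(X_l)\mid\phi_0,\dots,\phi_k]$. Then $X_k=\sum_{l\ge k}M^l_k$, so that
\[
X_{k+1}-X_k=-e_k(X_k)+\sum_{l>k}(M^l_{k+1}-M^l_k).
\]
For $F=e_l(X_l)$, Jensen's inequality gives $\E|M^l_{k+1}-M^l_k|\le\E|F-\E_{k+1}F|$. On the other hand, $\E|X_{k+1}-X_k|\ge\|W_{k+1}-W_k\|_\infty\ge\Delta-\eta$. Lemma~\ref{lem:influence} and $\eps\le\eta$ now yield
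\[
m(\Delta-\eta)\le2\Lambda\sum_{l=0}^m\bigl(\E|e_l(X_l)|+\eps\bigr)\le4\Lambda+6mN\Lambda\eta .
\]
By the choice of $\Delta$ we conclude that $m\Delta\le8\Lambda$.

\emph{Step 3: the steps in between.} Let $i\in J$ satisfy $i>i_k$ and, if $k<m$, also $i<i_{k+1}$. Both $V_{i-1}-W_k$ and $V_i-W_k$ are bounded by $\Delta$ in modulus, and they are convex between consecutive points of $Z_{i_k}$. Hence $\delta_i=V_i-V_{i-1}\ge0$ satisfies
\[
|\delta_i'|\le\varrho:=\min\Bigl(1,\frac{4\Delta}{\dist(\cdot,Z_{i_k})}\Bigr),\qquad\text{where }\int_{-1}^1\varrho\le CN\Delta\log(1/\eps).
\]
Since $\delta_i(-1)=0$, we have $h^2/4\le\|\delta_i\|_\infty^2\le2\int\delta_i\varrho$. The sum of these $\delta_i$ is at most $\Delta$, so their number is at most $CN(\Delta/h)^2\log(1/\eps)$. Together with Step~2 this gives
\[
|J|\le(8\Lambda/\Delta+1)\,CN(\Delta/h)^2\log(1/\eps).
\]
As $\Delta/h=28N\Lambda E$ and $h\le1$, the bound \eqref{eq:class} follows.
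\end{proof}

\section{Sensitivity analysis of the real problem}\label{sec:real}

If the coefficient $A$ is varied in the direction $S$, the value of a solution at a point changes at the rate $-\int S\nabla u\cdot\nabla G$. Our aim is therefore to bound $\int|\nabla u||\nabla G|$.

In this section $A\in\A_3(K)$ is smooth and $\mathcal L=\div(A\nabla\,\cdot)$. By \eqref{eq:green} and the Harnack inequality there is $H=\exp(C\sqrt K)$ with the following property. The Green function with pole $0$ of any smooth bounded domain containing $B_R$ satisfies
\begin{equation}\label{eq:H}
G(x)\le H/|x|\quad\text{for }0<|x|\le R/2,
\end{equation}
and it varies by at most a factor $H$ on each shell $\{\rho/2<|x|<4\rho\}$ with $\rho\le R/8$. With $\alpha$ from Theorem~\ref{thm:DGN} we put
\[
\eps=\alpha^2,\qquad\eps_0=\eps/H,\qquad b=K^{1/3}(\log K)^{2/3},
\]
and we fix a power of two $\Theta\in[KH/\eps,2KH/\eps]$. The logarithms of $1/\eps$, $1/\eps_0$ and $\Theta$ are at most $C\sqrt K$, and $e^b$ exceeds every $P$.

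\subsection{Estimates on a single shell}

Let $u$ be a real solution of $\mathcal Lu=0$ near $\overline{B_R}$ with $|u|\le1$. For $r\le R$ let $G_r$ be the Green function of $B_r$ with pole $0$. Let $\mu_r$ be the image under $u$ of the harmonic measure of $B_r$ at $0$. It has mean $u(0)$, and we denote its potential by $U_r$. For $\psi\in C^2$ we have $\mathcal L\psi(u)=\psi''(u)A\nabla u\cdot\nabla u$, so Green's formula and Taylor's formula give
\[
\int(G_R-G_r)\,\psi''(u)\,A\nabla u\cdot\nabla u=\int\psi\dd\mu_R-\int\psi\dd\mu_r=\int\psi''(c)\,(U_R-U_r)(c)\dd c .
\]
In particular $U_r\le U_R$.

In this subsection and the next one we take $R=\Theta$ and abbreviate
\begin{gather*}
G=G_\Theta,\qquad\mu=\mu_\Theta,\qquad\ell=\|U_\Theta-U_{1/2}\|_\infty+\eps,\\
\Sigma=\{1<|x|<2\},\qquad\Sigma'=\{1/2<|x|<4\}.
\end{gather*}
The identity above shows that every Borel function $\varphi\ge0$ satisfies
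\begin{equation}\label{eq:localtime}
\int(G-G_{1/2})\,\varphi(u)\,A\nabla u\cdot\nabla u\le\ell\,\|\varphi\|_{L^1(\R)} .
\end{equation}
Note that $G_{1/2}=0$ outside $B_{1/2}$. For an open interval $I\subset[-1,1]$ we introduce the tent function $\tau_I=\dist(\cdot,\R\setminus I)$ and its mass $p_I=\int\tau_I\dd\mu$.

\begin{lemma}\label{lem:tent}
Let $D=\tau_I(u)+\eps_0$. Then
\begin{align}
\int_{\Sigma'}\frac{G|\nabla u|^2}{D}\one_I(u)&\le C\sqrt K\,\ell,\label{eq:t1}\\
\int_{\Sigma'}GD+\int_\Sigma\frac{D|\nabla G|^2}{G}&\le P(p_I+\ell),\label{eq:t2}\\
K\int_{\partial B_s}\bigl(D|\nabla G|+G|\nabla u|\one_I(u)\bigr)&\ge p_I-4\ell\qquad\text{for }1<s<2.\label{eq:t3}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:t1} is \eqref{eq:localtime} with $\varphi=\one_I/(\tau_I+\eps_0)$. For the other bounds we approximate $\tau_I$ uniformly by smooth functions $\psi$ that are supported in $I$ and satisfy $0\le\psi\le\tau_I$, $|\psi'|\le1$ and $\|\psi''\|_{L^1}\le4$. Green's formula on $B_\Theta\setminus B_s$ reads
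\[
\int\psi\dd\mu=\int_{B_\Theta\setminus B_s}G\,\mathcal L\psi(u)+\int_{\partial B_s}\bigl(GA\nabla\psi(u)-\psi(u)A^T\nabla G\bigr)\cdot\frac{x}{|x|}.
\]
The volume integral is at most $4\ell$ by \eqref{eq:localtime}, which proves \eqref{eq:t3}.

Let $X$ be the diffusion generated by $\mathcal L$, let $T_r$ be its exit time from $B_r$, and let $O$ be the time it spends in $\Sigma'$ before $T_\Theta$. By \eqref{eq:green} we have $\E O\le C$ for every starting point, so the Markov property gives $\Prob(O>t)\le2e^{-ct}$. Now start $X$ at $0$. Let $\sigma_t$ be the first moment at which the time spent in $\Sigma'$ exceeds $t$, or $T_\Theta$ if that comes earlier. As $T_{1/2}\le\sigma_t\le T_\Theta$, Dynkin's formula and \eqref{eq:localtime} yield
\[
\E\,\psi(u(X_{\sigma_t}))\le\int\psi\dd\mu+\int(G-G_{1/2})\,|\mathcal L\psi(u)|\le p_I+4\ell .
\]
Consequently, using $\psi\le1$ and $\ell\ge\eps$,
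\begin{align*}
\int_{\Sigma'}G\psi(u)&=\int_0^\infty\E\bigl[\psi(u(X_{\sigma_t}))\one_{O>t}\bigr]\dd t\\
&\le\int_0^\infty\min(p_I+4\ell,2e^{-ct})\dd t\le C\sqrt K\,(p_I+\ell).
\end{align*}
Since $\eps_0\int_{\Sigma'}G\le C\ell$, this bounds the first term in \eqref{eq:t2}. For the second term apply \eqref{eq:cacc} to $G$ with $\kappa=K^{-1/2}$ and $\zeta=\zeta_0\sqrt D$, where $\zeta_0$ is a cutoff between $\Sigma$ and $\Sigma'$. On $\Sigma'$ the function $G^\kappa$ varies by at most the factor $H^\kappa\le C$. Thus
\[
\int_\Sigma\frac{D|\nabla G|^2}{G}\le CK^2\int_{\Sigma'}\Bigl(GD+\frac{G|\nabla u|^2}{D}\one_I(u)\Bigr),
\]
and both terms on the right have been estimated.
\end{proof}

\subsection{Counting the wells}

An interval with $p_I\gg\ell$ plays the role of a well. The next lemma shows that each well uses up a definite part of the Dirichlet energy of $\log G$. As in \cite{BS}, we work on suitably chosen spheres, and it is essential that they are two-dimensional.

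\begin{lemma}\label{lem:wells}
If $I_1,\dots,I_n\subset[-1,1]$ are disjoint open intervals with $p_{I_k}\ge e^b\ell$, then $n\le Cb/\log K$.
\end{lemma}

\begin{proof}
Fix $I=I_k$ and write $p=p_I$. By Chebyshev's inequality there is a set $\mathcal R_k\subset(1,2)$ of measure at least $1/2$ such that, for $s\in\mathcal R_k$, the three integrands in \eqref{eq:t1} and \eqref{eq:t2} have integrals at most $Pp$ over $\partial B_s$. For these radii the function $\sqrt{GD}$ has squared $H^1(\partial B_s)$ norm at most $Pp$, so $\int_{\partial B_s}(GD)^2\le Pp^2$ by the Sobolev inequality. Moreover, \eqref{eq:t3} and the Cauchy--Schwarz inequality give
\[
p/2\le(Pp)^{1/2}\Bigl(\int_{\partial B_s}GD\Bigr)^{1/2},\qquad\text{that is,}\qquad\int_{\partial B_s}GD\ge p/P .
\]
By the Paley--Zygmund inequality, $GD\ge p/P$ on a subset of $\partial B_s$ of area at least $1/P$. In view of \eqref{eq:H} we have $G\eps_0\le\eps\le e^{-b}p$ on $\Sigma$, so also $G\tau_I(u)\ge p/P$ on this subset.

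Now define
\[
\Xi_k=\log\bigl(1+\lambda G\tau_I(u)\bigr),\qquad\lambda=\frac1{K\ell}.
\]
This function vanishes where $u\notin I$. For $s\in\mathcal R_k$ it is at least $\log(e^b/P)\ge b/2$ on a subset of $\partial B_s$ of area $1/P$. On $\Sigma$ we have $(\lambda G)^{-1}\ge\eps_0$, and hence $\lambda G/(1+\lambda G\tau_I(u))^2\le1/D$. It follows that
\[
|\nabla\Xi_k|^2\le2\Bigl(|\nabla\log G|^2+\lambda\frac{G|\nabla u|^2}{D}\Bigr)\one_I(u).
\]
We sum over $k$, and use \eqref{eq:t1} and \eqref{eq:cacc} with $\kappa=-1$. This yields
\begin{equation}\label{eq:budget}
\sum_{k=1}^n\int_\Sigma|\nabla\Xi_k|^2\le CK+Cn .
\end{equation}

A function $f$ that vanishes on half of $\partial B_s$ satisfies Trudinger's inequality $\|f\|_{L^q}\le C\sqrt q\,\|\nabla f\|_{L^2}$ on $\partial B_s$ for all $q\ge2$, see \cite{Trudinger}. On each sphere, all but at most one of the $\Xi_k$ vanish on half of it. With $q=\log K$ we have $P^{-1/q}\ge c$. Thus $\int_{\partial B_s}|\nabla\Xi_k|^2\ge cb^2/\log K$ for all but at most one of the indices $k$ with $s\in\mathcal R_k$. Integration in $s$ and \eqref{eq:budget} give
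\[
(n/2-1)\,cb^2/\log K\le CK+Cn .
\]
The assertion follows because $K\log K/b^2=b/\log K$.
\end{proof}

\begin{corollary}\label{cor:shell}
There is a set $Z\subset[-1,1]$ of at most $N=\lceil Cb/\log K\rceil$ points, containing $\pm1$, such that
\[
\int\dist(s,Z)\dd\mu(s)\le e^{2b}\ell .
\]
Moreover, $\int_\Sigma|\nabla u||\nabla G|\le e^{2b}\ell$.
\end{corollary}

\begin{proof}
The mass $p_I$ depends continuously on the endpoints of $I$. Starting at $-1$, we cut $[-1,1]$ into consecutive intervals with $p_I=e^b\ell$, followed by at most one interval with $p_I<e^b\ell$. Let $Z$ be the set of endpoints. Lemma~\ref{lem:wells} bounds its size, and $\dist(\cdot,Z)=\sum_I\tau_I$ on $[-1,1]$ gives the first estimate. By \eqref{eq:t1}, \eqref{eq:t2} and the Cauchy--Schwarz inequality, each $I$ satisfies $\int_\Sigma|\nabla u||\nabla G|\one_I(u)\le Pe^b\ell$. Since $\nabla u=0$ almost everywhere on $\{u\in Z\}$, summation gives the second estimate.
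\end{proof}

\subsection{Summation over the scales}

\begin{theorem}\label{thm:sensitivity}
Let $A\in\A_3(K)$ be smooth, let $G$ be the Green function with pole $0$ of a smooth bounded domain containing $B_1$, and let $\mathcal Lu=0$ in $B_1$. Then
\[
\int_{B_{1/2}}|\nabla u||\nabla G|\le\exp\bigl(CK^{1/3}(\log K)^{2/3}\bigr)\sup_{B_1}|u| .
\]
\end{theorem}

\begin{proof}
We may assume that $u$ is real and $|u|\le1$. For $j\ge2$ put $\rho_j=2^{-j}$, and let $t_j$ be the integral of $|\nabla u||\nabla G|$ over $\{\rho_j<|x|<2\rho_j\}$. By \eqref{eq:cacc} and \eqref{eq:green} we have $t_j\le CK\osc_{B_{4\rho_j}}u$. The indices with $\Theta\rho_j>1/2$ therefore contribute at most $P$. By Theorem~\ref{thm:DGN}, those with $j>1/\eps$ contribute at most $P\alpha^{-1}2^{-1/\alpha}\le1$.

For the remaining $j$ put $R=\Theta\rho_j$ and $\ell_j=\|U_R-U_{\rho_j/2}\|_\infty+\eps$. In $B_R$ the function $G-G_R$ solves the homogeneous adjoint equation, and it lies between $0$ and $H/R$ by \eqref{eq:H}. According to \eqref{eq:cacc}, replacing $G$ with $G_R$ changes $t_j$ by at most $CKH/\Theta\le C\eps$. The integral is invariant under rescaling, so Corollary~\ref{cor:shell} yields $t_j\le2e^{2b}\ell_j$.

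Divide these indices into residue classes modulo $\log_2(2\Theta)$. Within one class the intervals $[\rho_j/2,\Theta\rho_j]$ are adjacent. By Corollary~\ref{cor:shell}, the measures $\mu_r$ at their endpoints satisfy the assumptions of Theorem~\ref{thm:variation} with $E=e^{2b}$. We obtain
\[
\sum_j\ell_j\le C\sqrt K\,e^{4b}\,(C\sqrt K)^{3N}\le e^{Cb},
\]
because $N\log K\le Cb$.
\end{proof}

\section{H\"older estimates for complex coefficients}\label{sec:complex}

Let $A\in\A_3(K)$ and $S$ be smooth and real with $\|S\|_\infty\le1$, and put $A_z=A+zS$. For $|z|\le1/2$ we have $\Re(A_z\xi\cdot\bar\xi)\ge|\xi|^2/2$ for all $\xi\in\C^3$. For real $z$ in this range, $2A_z\in\A_3(10K)$. We adjust the constant in $\alpha$ accordingly.

With $r_j=2^{-j}$, equip $\mathcal X_j=H^{1/2}(\partial B_{r_j})/\C$ with the scale invariant norm
\[
\|f\|_j^2=r_j^{-1}\min\Bigl\{\int_{B_{r_j}}|\nabla v|^2:\ v=f\text{ on }\partial B_{r_j}\Bigr\}.
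\]
Every solution of $\div(A_z\nabla u)=0$ in $B_{r_j}$ satisfies $\|u\|_j^2\le r_j^{-1}\int_{B_{r_j}}|\nabla u|^2\le P\|u\|_j^2$. For $j\le k$ the transfer operator $T_z^{j,k}:\mathcal X_j\to\mathcal X_k$ maps Dirichlet data to the trace of the solution on $\partial B_{r_k}$. It is holomorphic in $z$, and $T_z^{k,l}T_z^{j,k}=T_z^{j,l}$.

\begin{lemma}\label{lem:transfer}
There are $P_0=K^C$ and $M=e^{Cb}$ such that, for $|z|<1/2$ and $x\in(-1/2,1/2)$,
\[
\|T_z^{j,j+1}\|\le P_0,\qquad\|T_x^{j,k}\|\le P_02^{-\alpha(k-j)},\qquad\|\partial_xT_x^{j,k}\|\le M .
\]
\end{lemma}

\begin{proof}
By scaling let $j=0$. The first bound is the energy estimate. The second one follows from Poincar\'e's inequality, Theorem~\ref{thm:DGN} and \eqref{eq:cacc}.

For the third bound let $u$ be the solution for $A_x$ with data of norm one. After subtracting a constant we have $\|u\|_{H^1(B_1)}+\sup_{B_{3/4}}|u|\le P$. The derivative $\dot u\in H^1_0(B_1)$ with respect to $x$ solves $\div(A_x\nabla\dot u)=-\div(S\nabla u)$. Hence $\|\nabla\dot u\|_{L^2(B_1)}\le P$, which covers $k\le1$. For $y\in B_{1/2}$ and the Green function $G$ of $B_1$ for $A_x$ with pole $y$ we have
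\[
|\dot u(y)|\le\int_{B_{1/8}(y)}|\nabla u||\nabla G|+\int_{B_1\setminus B_{1/8}(y)}|\nabla u||\nabla G|\le e^{Cb}.
\]
Here we used Theorem~\ref{thm:sensitivity} in $B_{1/4}(y)$ for the first integral. For the second one we used \eqref{eq:green} and the Caccioppoli inequality, which holds up to $\partial B_1$ since $G$ vanishes there. Finally, for $r\le1/4$ the Caccioppoli inequality for $\dot u$ gives
\[
r^{-1}\int_{B_r}|\nabla\dot u|^2\le CK\sup_{B_{2r}}|\dot u|^2+Cr^{-1}\int_{B_{2r}}|\nabla u|^2\le e^{Cb}.\qedhere
\]
\end{proof}

The lemma controls only the first derivative, and only on the real axis. We now show that this suffices.

\begin{theorem}\label{thm:holder}
Let $A\in\A_3(K)$, and let $S$ be a real measurable matrix field with
\[
\|S\|_\infty\le\exp\bigl(-CK^{1/3}(\log K)^{2/3}\bigr).
\]
With $\beta=\exp(-C\sqrt K)$, every solution of \eqref{eq:main} in a ball $B_R(x)$ satisfies
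\begin{equation}\label{eq:morrey}
\int_{B_r(x)}|\nabla u|^2\le K^C\Bigl(\frac rR\Bigr)^{1+2\beta}\int_{B_R(x)}|\nabla u|^2\qquad\text{for }0<r\le R .
\end{equation}
In particular, all solutions are locally H\"older continuous with exponent $\beta$.
\end{theorem}

\begin{proof}
We first consider the smooth family $A_z$ from above. Put $\kappa=K^{1/4}$, $m=\lfloor e^\kappa\rfloor$ and
\[
y_s=2^{-s}M^{-1}e^{-6\kappa},\qquad D_s=\{z:\ |\Re z|\le2y_s,\ |\Im z|\le y_s\}.
\]
We show by induction on $s$ that
\begin{equation}\label{eq:induction}
\|T_z^{j,k}\|\le2P_0\qquad\text{for }z\in D_s,\ 0\le k-j\le m^s .
\end{equation}
For $s=0$ this is contained in Lemma~\ref{lem:transfer}.

Assume \eqref{eq:induction}, and let $z\in D_{s+1}$, $x=\Re z$ and $k-j\le m^s$. The upper and lower half discs of radius $y_s$ about $x$ lie in $D_s$. The holomorphic function $z'\mapsto T_{z'}^{j,k}-T_x^{j,k}$ has norm at most $3P_0$ on them, and at most $My_s\le e^{-6\kappa}$ on their diameter. Seen from $z$, the diameter has harmonic measure at least $1-\frac4\pi\arctan\frac12>\frac13$. The two-constants theorem gives
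\[
\|T_z^{j,k}-T_x^{j,k}\|\le\gamma:=3P_0e^{-2\kappa}.
\]
If $k-j\le m^{s+1}$, we factor $T_z^{j,k}$ into at most $m$ such operators, write each factor as its value at $x$ plus an error, and expand. Any product of consecutive factors at $x$ is itself a real transfer operator and has norm at most $P_0$. Hence
\begin{equation}\label{eq:close}
\|T_z^{j,k}-T_x^{j,k}\|\le P_0\bigl((1+P_0\gamma)^m-1\bigr)\le6P_0^3e^{-\kappa}\le\tfrac14 .
\end{equation}
This completes the induction.

Let $n=\lceil\alpha^{-2}\rceil$. There is $s\le C\kappa$ with $m^s\ge n$. For $z\in D_s$, \eqref{eq:close} and Lemma~\ref{lem:transfer} yield $\|T_z^{j,j+n}\|\le\frac14+P_02^{-1/\alpha}\le\frac12$. Together with \eqref{eq:induction} we get $\|T_z^{0,k}\|\le4P_02^{-k/n}$ for all $k$. Taking $z=\ii y_s$ proves \eqref{eq:morrey} with $\beta=1/n$ for all smooth coefficients whose imaginary part is bounded by
\begin{equation}\label{eq:radius}
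y_s\ge M^{-1}\exp(-CK^{1/4})\ge e^{-Cb}.
\end{equation}

For measurable coefficients, mollify $A$ and $S$ and solve the Dirichlet problems in $B_R(x)$ with the boundary values of $u$. By the energy estimate and dominated convergence, these solutions converge to $u$ in $H^1$, so \eqref{eq:morrey} persists. H\"older continuity follows from Morrey's lemma.
\end{proof}

\begin{remark}
The assumptions of Theorem~\ref{thm:holder} are invariant under taking adjoints. By \cite{Auscher}, the estimate \eqref{eq:morrey} for an operator and its adjoint in all balls implies Gaussian upper bounds for the heat kernel. These bounds therefore hold in the same range of $S$.
\end{remark}

\section{Construction of unbounded solutions}\label{sec:example}

In this section $d\ge3$ is arbitrary. We construct a family of real coefficients, affine in a parameter $z$, for which the decay rate of a solution at the origin changes by a fixed amount within an extremely short interval of $z$. Subharmonicity then forces growth for a nearby complex $z$.

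\subsection{A diffusion in a lattice of wells}

Let $m$ be a large even integer, let $L$ be large, and put $\delta=1/10$ and $Q=(0,mL)^{d-1}$. Choose a smooth, even and $L$-periodic function $\phi$ with $0\le\phi'\le\delta$ on $[0,L/2]$ and $\phi'=\delta$ on $[1,L/2-1]$. Put $\Phi(y)=\sum_j\phi(y_j)$. For $(t,y)\in(0,\infty)\times Q$ we consider
\begin{equation}\label{eq:cyl}
\div_{t,y}\bigl(e^{-t-\Phi(y)}a\,\nabla_{t,y}v\bigr)=0,\qquad a=\begin{pmatrix}1&-w^T\\-w&I\end{pmatrix},
\end{equation}
with a smooth vector field $w(t,y)$. For real $w$ with $|w|<1$, this is the equation of the diffusion with generator
\begin{equation}\label{eq:generator}
a:\nabla^2_{t,y}+(-1+w\cdot\nabla\Phi-\div_yw)\,\partial_t+(w-\partial_tw-\nabla\Phi)\cdot\nabla_y .
\end{equation}
We call this diffusion the particle. We let it run in $y\in\R^{d-1}$ and regard it as killed once $y$ has reached $\partial Q$.

The points $p\in\{0,\dots,m\}^{d-1}$ are called \emph{cells}. A cell is interior if $Lp\in Q$, and its \emph{core} is $\{y:|y-Lp|_\infty\le L/4\}$. We cut the cylinder into slabs of height $L^2$ and place one gate in each slab.

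\begin{definition}[Gate]
Let $p$ be an interior cell and $q=p+e$, where $\pm e$ is a coordinate vector. On the slab $0\le t\le L^2$, the gate $(p,q,z)$ is the field
\[
w(t,y)=2\delta z\,\chi(t/L^2)\,\zeta_e(y/L-p)\,e .
\]
Here $\chi$ and $\zeta_e$ are fixed smooth functions with values in $[0,1]$. The function $\chi$ is supported in $(1/3,2/3)$ and equals $1$ on $[0.4,0.6]$. The function $\zeta_e(\xi)$ is supported where $-0.2<\xi\cdot e<0.7$ and the other coordinates have modulus below $0.4$. It equals $1$ where $-0.1\le\xi\cdot e\le0.6$ and the other coordinates have modulus at most $0.3$.
\end{definition}

\begin{lemma}\label{lem:gate}
For every large $L$ there is a continuous function $\varpi:[0,1]\to[0,1]$, with $\varpi<1/4$ on $[0,1/4]$ and $\varpi(1)>3/4$, that has the following property. Let all gates have parameters in $[0,1]$. Start the particle on top of a slab with gate $(p,q,z)$ and stop it when it first reaches the bottom. Up to errors of $e^{-cL}$ in the probabilities, uniformly in the starting point and the other gates, we have:
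\begin{enumerate}
\item[(i)] If $z=0$, the particle is killed or ends in the core of an interior cell.
\item[(ii)] If it starts in the core of an interior cell other than $p$, it ends in that core.
\item[(iii)] If it starts in the core of $p$ and $z=1$, it ends in the core of $q$ when $q$ is interior, and is killed otherwise.
\item[(iv)] If it starts in the core of $p$ and $q=p+e_1$ is interior, it ends in the core of $q$ with probability $\varpi(z)$ and in the core of $p$ with probability $1-\varpi(z)$.
\end{enumerate}
Here ending in a core includes that the particle has not been killed.
\end{lemma}

\begin{proof}
The martingale part $Y$ of each coordinate is $\sqrt2$ times a Brownian motion. By the exponential martingale inequality and a union bound over integer times, outside an event of probability $e^{-cL}$ we have
\[
|Y_s-Y_{s'}|\le10^{-3}(L+|s-s'|)\qquad\text{for all }s,s'\le2L^2 .
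\]
We discard the exceptional event and note two consequences.

First, the drift of $t$ in \eqref{eq:generator} lies in $[-1.05,-0.95]$. Thus $t$ decreases at a speed between $0.9$ and $1.1$, up to an additive error of $L/1000$. The particle reaches the bottom before time $2L^2$ and does not meet the support of any other gate. It spends the first $L^2/4$ units of time where $w=0$. Later it spends a time interval of length $L^2/10$ where $0.4<t/L^2<0.6$. After its first visit to $t=0.3L^2$ it stays where $w=0$, for a time of at least $L^2/4$. We call these three periods the initial, active and final phase.

Second, a $y$-coordinate cannot travel the distance $L/100$ against a drift of size at least $\delta/3$. Along such a drift it covers the distance $2L$ within time $CL$.

Where $w=0$, the coordinates are independent and each $y_j$ has generator $\partial^2-\phi'\partial$. Starting from $y\in[0,L/2]$, this process hits $L\Z$ after the expected time
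\[
\int_0^y\int_r^{L/2}e^{\phi(r)-\phi(s)}\dd s\dd r\le CL .
\]
By symmetry and the Markov property, it hits $L\Z$ within time $L^2/10$ with probability at least $1-e^{-cL}$, from any starting point. Afterwards it stays within $L/4$ of the point it has hit. This proves (i).

In the situation of (ii) the particle stays within $0.3L$ of the center of its cell in each coordinate. It never meets the support of $w$, and the drift carries it into the core.

If the particle starts in the core of $p$, the same holds for the coordinates orthogonal to $e$, whose drift is unchanged. The coordinate $\sigma=(y-Lp)\cdot e$ stays in $[-0.3L,1.3L]$. In the final phase it hits $0$ or $L$ and remains near that value. So the particle ends in the core of $p$ or of $q$, and in the second case it is killed if $q$ is not interior. If $z\le1/4$, the drift of $\sigma$ on $[1,L/2-1]$ is always at most $-\delta/3$, so the particle ends at $p$. If $z=1$, the drift of $\sigma$ is at least $\delta$ on $[-0.3L,L-1]$ during the active phase, and it equals $\delta$ on $[0.7L,L-1]$ at all times. Hence the particle ends at $q$, which proves (iii).

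For (iv) it remains to see that the starting point in the core is irrelevant. During the initial phase, couple two particles so that their $t$-coordinates agree. For each $j$, run the two copies of $y_j-Lp_j$ independently until their moduli agree. Then let them move identically or as mirror images until they vanish, and identically thereafter. This is a coupling because $\phi$ is even. The copies have met by the time the one that started farther out reaches $0$. With probability $1-e^{-cL}$ this happens for all $j$ within the initial phase.

Finally, let $\varpi(z)$ be the expectation of $g(y)$ at the bottom of the slab, for the particle started at $(L^2,Lp)$ with no other gate present and without killing. Here $g$ is continuous with values in $[0,1]$, and equals $1$ on the core of $q$ and $0$ on the core of $p$. The diffusion is nondegenerate and its coefficients depend smoothly on $z$, so $\varpi$ is continuous.
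\end{proof}

\subsection{Amplification of a small bias}

We list gates in the order in which the particle meets them. A finite list is repeated periodically in $t$. We denote the period by $T$, so that each period lies between two consecutive multiples of $T$.

\begin{lemma}\label{lem:program}
There are $c_1,C_1>0$ such that the following holds for large $m$, with $L=C_1m^{d-1}$ and $\eta=\exp(-c_1m^{d-1})$. There exist a list of gates with parameters $0$, $1$ or $z$, an interior cell $o$, numbers $1/4\le z_*<z^*\le1$ with $z^*-z_*\le4\eta$, and numbers $\lambda_-\in[e^{-2},1]$ and $\lambda_+\ge1.08\lambda_-$, such that:
\begin{enumerate}
\item[(i)] For $0\le z\le z_*$, a particle started anywhere on top of a period reaches its bottom alive with probability at most $\lambda_-$.
\item[(ii)] For $z=z^*$, a particle started in the core of $o$ on top of a period first reaches its bottom alive and in the core of $o$ with probability at least $\lambda_+$.
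\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the threshold.} For $0\le i\le1/(2\eta)$ let $z_i$ be the smallest solution of $\varpi(z)=1/4+i\eta$. These points increase and lie in $[1/4,1]$, so two consecutive ones, $z_*$ and $z^*$, are at most $4\eta$ apart. Put $u_0=\varpi(z_*)$ and $v_0=\varpi(z^*)=u_0+\eta$. Then $\varpi\le u_0$ on $[0,z_*]$.

Given $u_j<v_j$ with midpoint $x_j$, let $f_j(x)=x^2$ if $x_j\ge1/2$, and $f_j(x)=1-(1-x)^2$ otherwise. Put $u_{j+1}=f_j(u_j)$ and $v_{j+1}=f_j(v_j)$. The gap $v_j-u_j$ is multiplied by $2\max(x_j,1-x_j)\ge1$. In the first case $x_{j+1}=x_j^2+(v_j-u_j)^2/4$, and the second case is symmetric. As long as the gap is at most $1/10$, the next midpoint therefore stays in $[1/4,3/4]$, and one of any two consecutive factors is at least $1.2$. Let $k\le C\log(1/\eta)$ be the first index with $v_k-u_k>1/10$. Then $v_k-u_k\le0.15$ and $0.175\le u_k\le0.75$. Hence $\lambda_-=u_k+0.01$ and $\lambda_+=v_k-0.01$ have the stated size. The maps $F_j=f_{j-1}\circ\dots\circ f_0$, with $F_0=\id$, are increasing on $[0,1]$.

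\emph{Step 2: the gates.} In this step we ignore the errors in Lemma~\ref{lem:gate}. Interior cells with only even coordinates are called registers, and all other interior cells are called lanes. Since $d-1\ge2$, the lanes form a connected set to which every register is adjacent. A sequence of at most $Cm$ gates with parameter $1$, running through lanes, \emph{moves} a particle from one given interior cell to another one, or to the boundary. It does not affect a particle in any other register.

If $c_1$ is small, then $k+3\le(m/2-1)^{d-1}$, and we can choose distinct registers $o,o',h_0,\dots,h_k$. For distinct registers $r,r'\notin\{h_0,\dots,h_j\}$ we construct a list $\mathcal T_j(r,r')$ with the following effect. A particle in $r$ ends in $r'$ with probability $F_j(\varpi(z))$ and in $r$ otherwise. A particle in any other register outside $\{h_0,\dots,h_j\}$ stays there.
\begin{itemize}
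\item For $j=0$, move $r$ to $h_0$, apply the gate $(h_0,h_0+e_1,z)$, move $h_0+e_1$ to $r'$, and move $h_0$ to $r$.
\item If $f_j(x)=1-(1-x)^2$, then $\mathcal T_{j+1}(r,r')$ consists of two copies of $\mathcal T_j(r,r')$.
\item If $f_j(x)=x^2$, then $\mathcal T_{j+1}(r,r')$ consists of $\mathcal T_j(r,h_{j+1})$, followed by $\mathcal T_j(h_{j+1},r')$ and a move from $h_{j+1}$ to $r$.
\end{itemize}
The stated effect follows by induction, and $\mathcal T_j$ has at most $C3^jm$ gates.

The period begins with a gate with parameter $0$, after which a surviving particle is in an interior core. Next we collect all interior cells in $o$. To this end we apply a gate with parameter $1$ along each edge of a spanning tree rooted at $o$, beginning with the edges farthest from $o$. Then we apply $\mathcal T_k(o,o')$, move $o$ to the boundary, and move $o'$ to $o$. A particle that survives the first gate thus ends in $o$ with probability $F_k(\varpi(z))$ and is killed otherwise.

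\emph{Step 3: the errors.} The period has at most $\exp(Cm^{d-1})$ gates, with $C$ independent of $C_1$. By the strong Markov property the errors of Lemma~\ref{lem:gate} add up to at most $\exp(Cm^{d-1}-cL)$, which is below $0.01$ if $C_1$ is large. Since $F_k(\varpi(z))\le u_k$ for $z\le z_*$ and $F_k(\varpi(z^*))=v_k$, both assertions follow.
\end{proof}

\subsection{Passage to a complex parameter}

\begin{theorem}\label{thm:example}
Let $d\ge3$ and let $K$ be large. There are real symmetric measurable matrix fields $A$ and $S$ with
\[
I\le A\le KI,\qquad\|S\|_\infty\le\exp\bigl(-cK^{\frac{d-1}{2d}}\bigr),
\]
such that \eqref{eq:main} has a solution $u\in H^1(B_1;\C)$ that is unbounded in every neighborhood of the origin.
\end{theorem}

\begin{proof}
Let $a_z$ be the matrix in \eqref{eq:cyl} for the gates of Lemma~\ref{lem:program}. It is symmetric and affine in $z$. We consider it for complex $|z|<2$, where $|w|\le0.4$.

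\emph{Step 1: change of variables.} Put $R=mL$, and let $\Psi$ be a bi-Lipschitz homeomorphism from $[0,1]^{d-1}$ onto the closed upper unit hemisphere. The map
\[
x=r\,\Psi(y/R),\qquad r=\exp\Bigl(-\frac{t+\Phi(y)}{d-2}\Bigr),
\]
takes $(0,\infty)\times Q$ onto a bounded Lipschitz domain $\Omega^+\subset\{x_d>0\}$ that contains a half ball about the origin. Since $|\nabla\Phi|\le C$, its Jacobian matrix $J$ has singular values between $cr/R$ and $Cr$, and $|\det J|$ is comparable to $r^dR^{1-d}$. As $e^{-t-\Phi}=r^{d-2}$, equation \eqref{eq:cyl} becomes $\div(A_z\nabla u)=0$ with
\[
A_z=C_2R^{3-d}\,r^{d-2}\,\frac{Ja_zJ^T}{|\det J|}.
\]
For a suitable constant $C_2$ we obtain
\begin{equation}\label{eq:ellipticity}
I\le\Re A_z\le CR^2I,\qquad|\Im A_z|\le CR^2|\Im z| .
\end{equation}

Choose $g\in C_c^\infty(Q)$ with $0\le g\le1$ and $g=1$ on the core of $o$. Let $u_z\in H^1(\Omega^+)$ be the solution with the values $g$ on the image of $\{t=0\}$ and $0$ on $\{x_d=0\}$, and let $v_z$ be its pullback to the cylinder. By the Lax--Milgram lemma, $u_z$ is holomorphic and bounded in $z$ as an element of $H^1(\Omega^+)$. If we reflect the coefficient across $\{x_d=0\}$, the odd extension of $u_z$ is a solution in a full neighborhood of the origin.

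\emph{Step 2: real parameters.} Let $\Gamma_n(z)$ be the mean of $v_z(nT,\cdot)$ over the core of $o$. This function is holomorphic. The trace theorem gives $|\Gamma_n(z)|\le e^{C'n}$ for $n\ge1$, with $C'$ depending on $m$ but not on $n$ or $z$. For $z\in[0,1]$ the function $v_z$ is bounded, smooth inside the cylinder and continuous up to its boundary. It is therefore the expectation of $g$ at the arrival of the particle at $t=0$, killed particles counting as zero. Lemma~\ref{lem:program} and the strong Markov property yield
\[
0\le \Gamma_n(z)\le\lambda_-^n\quad\text{for }0\le z\le z_*,\qquad \Gamma_n(z^*)\ge\lambda_+^n .
\]

\emph{Step 3: complex parameters.} Put $\theta=10^4\eta$, and consider the disc $|z-z_*|<\theta$ slit along $[z_*-\theta,z_*]\subset[0,z_*]$. Let $\omega$ be its harmonic measure at $z^*$, restricted to the circle. Mapping to a half disc by a square root shows that $\omega$ has total mass
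\[
|\omega|=\frac4\pi\arctan\sqrt{(z^*-z_*)/\theta}\le0.026 .
\]
Since $\log|\Gamma_n|$ is subharmonic, we get for every $n$
\[
\int\frac1n\log|\Gamma_n|\dd\omega\ge\log\lambda_+-(1-|\omega|)\log\lambda_-\ge\log1.08-2|\omega|>0.02 .
\]
The integrands are bounded above by $C'$. By Fatou's lemma there is a point $z$ on the circle with $\limsup_n\frac1n\log|\Gamma_n(z)|>0$. The corresponding solution $u_z$ is unbounded near the origin.

We rescale a small ball about the origin to $B_1$ and put $A=\Re A_z$ and $S=\Im A_z$ there, with $A=I$ and $S=0$ elsewhere. As $R=C_1m^d$, \eqref{eq:ellipticity} gives $I\le A\le Cm^{2d}I$ and $\|S\|_\infty\le Cm^{2d}\exp(-c_1m^{d-1})$. It remains to take the largest even $m$ with $Cm^{2d}\le K$.
\end{proof}

\begin{remark}
The example can be realized by a passive anisotropic medium. Multiplying the equation by $1+\ii\kappa$ with $\kappa=2\|S\|_\infty$ produces the coefficient $(A-\kappa S)+\ii(S+\kappa A)$. Its real and imaginary parts are both symmetric and positive definite, and it obeys the same bounds up to the values of the constants.
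\end{remark}

Combining Theorems~\ref{thm:holder} and~\ref{thm:example} gives the main result.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C,K_0>0$ such that \eqref{eq:result} holds for all $K\ge K_0$. In particular,
\[
\lim_{K\to\infty}\frac{\log\log(1/\theta_3(K))}{\log K}=\frac13 .
\]
\end{theorem}

\section{Conclusions}

We have shown that in three dimensions the De Giorgi--Nash theorem tolerates imaginary parts up to the size $\exp(-K^{1/3+o(1)})$, and no further. This is far larger than the optimal H\"older exponent and far smaller than any power of $1/K$. By \eqref{eq:radius} and Theorem~\ref{thm:example}, the exponent $1/3$ is also optimal in the real sensitivity estimate of Theorem~\ref{thm:sensitivity}. We do not know whether the factor $(\log K)^{2/3}$ in \eqref{eq:result} can be removed. For $d\ge4$ we have proved only the upper bound $\theta_d(K)\le\exp(-cK^{(d-1)/(2d)})$. A matching lower bound by the present method would need a substitute for Trudinger's inequality in Lemma~\ref{lem:wells}.

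\end{document}
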